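\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\D}{{\mathbb D}}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\Krejcirik}{Krej\v{c}i\v{r}\'{\i}k}

\begin{document}

\title[Bareket's conjecture for convex planar domains]{The Robin Laplacian --- Bareket's conjecture, convex planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Among convex planar domains of given area, the disk is shown to be the unique maximizer of the first Robin eigenvalue, for every negative value of the boundary parameter. This settles the convex planar case of a conjecture made by Bareket in 1977. Earlier results restricted either the size of the parameter or the shape of the convex domain.

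In the proof, a gradient bound allows the domain to be rounded off without lowering its eigenvalue. On the rounded domain, a product trial function reduces the problem to inequalities in one variable.

As a consequence, the disk has the smallest Sobolev trace constant among convex domains of the same area.
\end{abstract}

\maketitle

\section{\bf Introduction}

A reverse Faber--Krahn inequality is proved in this paper for the first eigenvalue $\lambda_1(\Omega;\alpha)$ of the Robin problem
\[
\begin{split}
-\Delta u & = \lambda u \ \quad \text{in $\Omega$,} \\
\frac{\partial u}{\partial \nu} + \alpha u & = 0 \qquad \text{on $\partial\Omega$,}
\end{split}
\]
when $\Omega$ is a convex planar domain and $\alpha$ is any negative number.

For $\alpha>0$ the ball minimizes $\lambda_1$ among domains of given volume, by theorems of Bossel \cite{B86} and Daners \cite{D06}. For $\alpha<0$, Bareket \cite{B77} conjectured in 1977 that the disk is instead the maximizer. Freitas and \Krejcirik\ \cite{FK15} discovered that some geometric hypothesis is needed, because annuli beat the disk when $|\alpha|$ is large. Attention then turned to simply connected domains in the plane and convex domains in all dimensions; see \cite{AFK17}, \cite{GKP26} and the survey \cite[{\S}5.4]{K26}. Even for convex planar domains the question has remained open.

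One class in which the inequality is known for all $\alpha<0$ is that of rectangular boxes, by a theorem of Laugesen \cite[Theorem 3.1(ii)]{L19}. The strategy of that paper is to separate variables and then prove monotonicity and convexity lemmas for functions of one variable, so that only the square and the degenerate rectangle are left as candidates. The convex case of Bareket's conjecture is not among the problems posed there.

\subsection*{Overview of results}
For each $\alpha<0$ we establish:
\begin{itemize}
\item maximality of the disk for $\lambda_1$ among convex planar domains of given area, with uniqueness (Theorem~\ref{main}),
\item the corresponding sharp bound on the Sobolev trace constant (Corollary~\ref{trace}),
\item a rounding principle: each convex planar domain contains a convex subdomain, with an explicit curvature bound, whose eigenvalue is at least as large (Theorem~\ref{rounding}).
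\end{itemize}

Our proof resembles the rectangular case in two ways. First, the ground state of a rectangle is $\cosh(k_1x_1)\cosh(k_2x_2)$. Near a side, one factor depends on the distance to that side, while the other grows toward the corners. The method of parallel coordinates \cite{PW61,FK15} keeps only a factor of the first kind, and so cannot concentrate where the boundary is most curved. We restore the second factor. For a domain of area $\pi$ our trial function is
\begin{equation}\label{trial}
u(x) = I_0(k\rho) \sqrt{1+\frac{|x|^2-\rho^2}{2}} , \qquad \rho = 1-\dist(x,\partial\Omega) ,
\end{equation}
where $I_0$ is the modified Bessel function and $-k^2$ is the eigenvalue of the unit disk. On the disk, the second factor equals $1$.

Second, the new factor produces an error term that is cubic in the support function. Convexity and central symmetry bound that term by its value for a degenerate rectangle, that is, a line segment. This bound is good enough once the domain has been rounded.

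Statements and their relation to earlier work are in Section~\ref{results}. Sections~\ref{lemmas}--\ref{eigenfunction} prepare the tools, and Section~\ref{proofs} proves the theorems.

\section{\bf Optimal convex domains for the first Robin eigenvalue}\label{results}

A \textbf{convex body} is a compact convex subset of the plane with nonempty interior. Its eigenvalue means that of its interior:
\[
\lambda_1(K;\alpha) = \min_{u \in H^1 \setminus 0} \frac{\int_K |\nabla u|^2 \, dx + \alpha \int_{\partial K} u^2 \, ds}{\int_K u^2 \, dx} .
\]
Write $\D$ for the closed unit disk.

\subsection*{First Robin eigenvalue}

\begin{theorem}[Maximizing the first Robin eigenvalue on convex domains]\label{main}
Let $\alpha<0$. If $K$ is a convex body and $K^*$ is a disk of the same area, then
\[
\lambda_1(K;\alpha) \leq \lambda_1(K^*;\alpha) ,
\]
with equality if and only if $K$ is a disk.
\end{theorem}

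Apart from boxes, the inequality was previously available in three regimes.

\emph{Weak coupling.} Freitas and \Krejcirik\ \cite{FK15} proved it for smooth planar domains when $|\alpha|$ lies below a bound depending on the area. The exact coupling at which the disk stops being maximal among all planar domains is the subject of the recent preprint \cite{T26}. Gavitone, \Krejcirik\ and Paoli \cite{GKP26} treated convex domains in every dimension, again for small $|\alpha|$.

\emph{Nearly circular domains.} Ferone, Nitsch and Trombetti \cite{FNT15} proved maximality of the ball in a neighborhood whose size depends on $\alpha$.

\emph{Strong coupling.} For a fixed smooth star-shaped domain, the inequality holds when $|\alpha|$ exceeds a threshold depending on that domain, by the asymptotics of Pankrashkin and Popoff \cite{PP15}.

Theorem~\ref{main} needs no condition on $\alpha<0$, no smoothness, and no closeness to the disk.

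If perimeter is fixed instead of area, then the ball is known to be maximal for all $\alpha<0$; see \cite{AFK17} for the plane, \cite{BFNT19} for convex domains, and \cite{Z26} in general. That inequality is weaker in our setting, because the disk with the same perimeter as $K$ is larger than $K^*$ and has a larger eigenvalue.

\subsection*{Trace constant}
For $k>0$ let
\[
\Lambda(K;k) = \min_{u \in H^1 \setminus H^1_0} \frac{\int_K (|\nabla u|^2 + k^2u^2) \, dx}{\int_{\partial K} u^2 \, ds} .
\]
This number is the lowest Steklov eigenvalue of $-\Delta+k^2$. The norm of the trace map from $H^1$ to $L^2(\partial K)$ is $\Lambda(K;1)^{-1/2}$.

\begin{corollary}[Minimizing the trace constant on convex domains]\label{trace}
For each $k>0$, the disk is the unique maximizer of $\Lambda(K;k)$ among convex bodies of given area.
\end{corollary}

The local version of this statement is in \cite{FNT15}.

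\subsection*{Rounding}
Call a convex body \textbf{$a$-rounded} if it has the form $K'+a\D$ for some compact convex set $K'$. For a smooth body this means the curvature is at most $1/a$.

\begin{theorem}[Rounding without lowering the eigenvalue]\label{rounding}
Let $\alpha<0$ and let $K$ be a convex body. Then $|\lambda_1(K;\alpha)|>\alpha^2$, and $K$ contains an $a$-rounded convex body $M$ with
\[
\lambda_1(M;\alpha) \geq \lambda_1(K;\alpha), \qquad \text{where } a = \frac{|\alpha|}{2\big(|\lambda_1(K;\alpha)|-\alpha^2\big)} .
\]
\end{theorem}

The corners are removed by passing to the union of all disks of a given radius inside the body. The same operation produces the Cheeger set of a convex planar domain \cite{KL06}.

\subsection*{Open problems}
We do not prove Bareket's inequality for nonconvex simply connected domains, nor for convex domains in higher dimensions. Convexity is used in the gradient bound (Proposition~\ref{gradient}), and the estimates in Section~\ref{parallel} are specific to convex sets in the plane.

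\section{\bf Monotonicity and convexity lemmas}\label{lemmas}

Only functions of one variable appear in this section. The constants
\[
\eta = 0.35 , \qquad \sigma = 1-\eta = 0.65
\]
are fixed for the rest of the paper. Given $k>0$, define for $0 \leq \rho \leq 1$ the functions
\[
U(\rho) = I_0(k\rho) , \qquad m = UU' , \qquad f = (U')^2+k^2U^2 ,
\]
\[
w = \Big(1-\frac{\rho^2}{2}\Big) f - \frac{5}{2}\rho m - (U^2-1) .
\]
Bessel's equation $U''+U'/\rho=k^2U$ gives $f=m'+m/\rho$. The product formula \cite[10.31.3]{DLMF} says that $U^2=\sum_{j \geq 0} b_j\rho^{2j}$, where
\begin{equation}\label{bj}
b_j = \frac{(2j)!}{(j!)^4}\Big(\frac{k}{2}\Big)^{2j} , \qquad \frac{b_j}{b_{j-1}} = \frac{2j-1}{2j^3}\,k^2 .
\end{equation}
Hence
\[
m = \sum_{j \geq 1} j b_j \rho^{2j-1} , \qquad f = \sum_{j \geq 1} 2j^2 b_j \rho^{2j-2} ,
\]
\begin{equation}\label{wseries}
w = \sum_{j \geq 1} b_j \Big( 2j^2 - \frac{(j+2)(2j+1)}{2}\rho^2 \Big) \rho^{2j-2} .
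\end{equation}
In particular $m$ and $f$ are increasing, and $f(0)=w(0)=2b_1=k^2$. The ratios $b_j/b_1$ with $j \geq 2$ increase with $k$, and
\begin{equation}\label{ratios}
\frac{b_2}{b_1} = 0.9375 , \quad \frac{b_3}{b_1} = 0.4340\ldots , \quad \frac{b_4}{b_1} = 0.1186\ldots \qquad \text{when $k^2=5$.}
\end{equation}

\begin{lemma}[Small $k$]\label{smallk}
If $k^2 \leq 5$ then $\int_0^1 f \, d\rho - m(1) - k^2 < 0$.
\end{lemma}
\begin{proof}
The expression equals $-b_1+\sum_{j \geq 2} jb_j/(2j-1)$. For $j \geq 5$ we have $b_j \leq 0.18\, b_{j-1}$ by \eqref{bj}. Therefore
\[
\sum_{j \geq 2} \frac{j}{2j-1}\frac{b_j}{b_1} \leq \frac23 (0.9375) + \frac35(0.435) + \frac47 \cdot \frac{0.119}{1-0.18} < 0.97 . \qedhere
\]
\end{proof}

\begin{lemma}[Bounds for the disk]\label{diskbounds}
Let $\beta=U'(1)/U(1)$. Then $k^2-\beta^2>\beta$. If $k^2 \geq 5$ then also $2\eta(k^2-\beta^2) \leq \beta$.
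\end{lemma}
\begin{proof}
Integrating the identity $\big(\rho^2(k^2U^2-(U')^2)\big)'=2k^2\rho U^2$ and using \eqref{bj}, we find
\[
(k^2-\beta^2)U(1)^2 = \sum_{j \geq 0} \frac{k^2b_j}{j+1} = \sum_{j \geq 1} \frac{2j^2}{2j-1}b_j .
\]
On the other hand $\beta U(1)^2 = m(1)=\sum_{j \geq 1} jb_j$. The first claim follows. For the second,
\[
\big(\beta-2\eta(k^2-\beta^2)\big)U(1)^2 = \sum_{j \geq 1} \frac{j(0.6j-1)}{2j-1}b_j \geq -\frac25 b_1 + \frac{2}{15}b_2 + \frac{12}{25}b_3 + \frac45 b_4 .
\]
When $k^2 \geq 5$ the right side exceeds $0.02\,b_1$, by \eqref{ratios}.
\end{proof}

\begin{lemma}[Minimum of $w$]\label{wmin}
If $k^2 \geq 5$ then $w(\rho) \geq k^2$ for $0 \leq \rho \leq \sigma$.
\end{lemma}
\begin{proof}
Since $\rho^2 \leq 0.4225$ and $(j+2)(2j+1) \leq 9j^2$, every term in \eqref{wseries} is nonnegative. The third term is at least $10.6\,b_3\rho^4 \geq 4.9\,b_2\rho^4$, because $b_3/b_2 \geq 25/54$. Keeping three terms gives
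\[
w-2b_1 \geq \rho^2\big( -4.5\,b_1 + (8-5.1\rho^2)b_2 \big) \geq \rho^2(-4.5\,b_1+5.8\,b_2) \geq 0 . \qedhere
\]
\end{proof}

The next quantity will bound the energy of the trial function \eqref{trial}. Write $z_+=\max(z,0)$, and put
\begin{align*}
\gamma(k) = \int_0^1 w \, d\rho - k^2 - \frac{m(1)}{2}
& + \frac38 \int_0^1 \frac{m}{\rho} \big(1+(\sigma-\rho)_+\big) \, d\rho \\
& + \frac14 \int_0^1 U^2 \Big( \frac34 + 5\max(\rho,\sigma) + \frac85 \rho^2 \Big) d\rho .
\end{align*}

\begin{lemma}[Large $k$]\label{largek}
If $k^2 \geq 5$ then $\gamma(k)<0$.
\end{lemma}
\begin{proof}
Termwise integration gives $\gamma(k)=\sum_{j \geq 0} q_jb_j$, where $q_0=p_0$ and
\begin{align*}
q_j & = \frac{11}{8}\cdot\frac{j}{2j-1} - 1 + \frac{3\sigma^{2j}}{16(2j-1)} + p_j - \begin{cases} 2 , & j=1, \\ 0 , & j \geq 2, \end{cases} \\
p_j & = \frac14 \Big( \frac{3}{4(2j+1)} + \frac{5}{2j+2} + \frac{5\sigma^{2j+2}}{(2j+1)(2j+2)} + \frac{8}{5(2j+3)} \Big) .
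\end{align*}
These rational numbers satisfy
\begin{align*}
q_0 &< 1.21, & q_1 &< -1.07, & q_2 &< 0.234, \\
q_3 &< 0.057, & q_4 &< -0.03, & q_5 &< -0.083 .
\end{align*}
The formulas show that $q_j$ decreases for $j \geq 2$, and so all later coefficients are negative. With $y=k^2$, the numbers $b_0,\dots,b_5$ are
\[
1, \quad \frac{y}{2}, \quad \frac{3y^2}{32}, \quad \frac{5y^3}{576}, \quad \frac{35y^4}{73728}, \quad \frac{7y^5}{409600} .
\]
Thus
\[
\frac{\gamma(k)}{y} < -0.535 + \frac{1.21}{y} + \big(0.022y - 1.4\cdot 10^{-6}y^4\big) + \big(0.0005y^2 - 1.4\cdot 10^{-5}y^3\big) .
\]
If $5 \leq y \leq 10$ then the last three terms add up to at most $0.242+0.22+0.05=0.512$.

Suppose $y \geq 10$. The first parenthesis is largest at $y^3=0.022/(5.6\cdot 10^{-6})$, where it is less than $0.261$. The second is largest at $y=500/21$, where it is less than $0.095$. The three terms therefore add up to at most $0.121+0.261+0.095=0.477$. In both cases $\gamma(k)<0$.
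\end{proof}

The last lemma concerns the support function $\ell|\cos\theta|$ of a line segment. Let
\[
\Phi(z) = (z-\sigma)^2(z-2\sigma)_+ , \qquad J(\ell) = \int_0^{2\pi} \Phi(\ell|\cos\theta|) \, d\theta , \qquad \delta_0 = \frac{\sigma^2}{2\eta} = \frac{169}{280} .
\]

\begin{lemma}[Convexity for the degenerate rectangle]\label{segment}
If $0 \leq \delta \leq \delta_0$ then
\[
J\Big(\frac{\pi}{2}(\sigma+\delta)\Big) + 4\pi\delta(\sigma-\eta\delta) \leq 3\pi\delta .
\]
\end{lemma}
\begin{proof}
The function $\Phi$ is convex and nondecreasing, and hence so is $J$. For $\ell \leq 2\sigma$ we have $J(\ell)=0$. For $\ell>2\sigma$, integration gives
\[
J(\ell) = \frac43 (2\ell^2+7\sigma^2)\sqrt{\ell^2-4\sigma^2} - 8\sigma(\ell^2+\sigma^2)\arccos\frac{2\sigma}{\ell} .
\]
Put $\ell=\pi(\sigma+\delta)/2$. When $\delta \leq 1/6$ we have $\ell<2\sigma$, and so $J(\ell)=0$. When $\delta=\delta_0$ we have $\ell<1.97$. Since $\sqrt{1.97^2-1.3^2}<1.4802$ and $\arccos(1.3/1.97)>0.85$, we obtain
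\[
J(1.97)<2.14<5(\delta_0-1/6).
\]
Convexity now implies $J(\ell) \leq 5(\delta-1/6)_+$ for $0 \leq \delta \leq \delta_0$.

For $\delta \leq 1/6$ the lemma follows from $4\sigma<3$. For $\delta>1/6$ it follows from
\[
1.4\pi\delta^2 - (5-0.4\pi)\delta + \frac56 > 0 ,
\]
which holds because $(5-0.4\pi)^2<14.1<14\pi/3$.
\end{proof}

\section{\bf The inner parallel sets of a convex body}\label{parallel}

We use standard facts about support functions and Hausdorff convergence, for which see \cite{S14}. If a convex body has support function $h(\theta)$, then the boundary point with outward normal $\nu=(\cos\theta,\sin\theta)$ is $x=h\nu+h'\nu^\perp$, for almost every $\theta$. Arclength corresponds to the measure $ds=(h+h'')\,d\theta$. The perimeter is $\int h \, d\theta$ and the area is $\frac12\int (h^2-h'^2)\,d\theta$. Integrals in $\theta$ run over $[0,2\pi]$.

For a convex body $K$ with inradius $r$, the inner parallel sets are
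\[
K_t = \{ x \in K : \dist(x,\partial K) \geq t \} , \qquad 0 \leq t \leq r .
\]
If $K=K'+a\D$ then $K_t=K'+(a-t)\D$ for $0 \leq t \leq a$.

In the rest of this section \emph{$K$ has area $\pi$}, so that $r \leq 1$. We always write
\[
\rho=1-t .
\]
For $t<r$ let $A_t$, $L_t$ and $h_t$ be the area, perimeter and support function of $K_t$, and let
\[
S_t = \int_{\partial K_t} |x|^2 \, ds , \qquad \Theta_t = \int (h_t^2+h_t'^2) \, d\theta .
\]
For $r \leq t \leq 1$ set $A_t=L_t=S_t=\Theta_t=0$. The excess perimeter is
\[
D_t = L_t-2\pi\rho , \qquad D = D_0 .
\]
By the isoperimetric theorem, $D \geq 0$ with equality only for the disk. The coarea formula gives
\begin{equation}\label{areas}
\int_0^t D_\tau \, d\tau = \pi\rho^2-A_t , \qquad \text{and so} \qquad \int_0^1 (D-D_t) \, dt = D .
\end{equation}

\begin{lemma}[Perimeter and second moment]\label{decay}
For $0 \leq t \leq 1$,
\[
D_t \leq D \qquad \text{and} \qquad S_t \leq S_0 - \int_0^t (4A_\tau+\Theta_\tau) \, d\tau .
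\]
\end{lemma}
\begin{proof}
The first inequality says $L_t+2\pi t \leq L_0$. It holds for $t<r$ because $K_t+t\D \subset K$, and for $t \geq r$ because $L_0 \geq 2\pi$.

For the second, suppose $K$ is a polygon. Then $S_t$ is continuous and piecewise smooth on $[0,r)$. Each side of $K_t$ moves inward at unit speed, and at a vertex with exterior angle $\omega$ each of the two adjacent sides shortens at rate $\tan(\omega/2)$. Summing over the vertices $x_i$ gives
\[
\frac{dS_t}{dt} = -2\int_{\partial K_t} x\cdot\nu \, ds - \sum_i 2\tan(\omega_i/2)\,|x_i|^2 \leq -4A_t - \sum_i \omega_i|x_i|^2 .
\]
The last sum is $\Theta_t$. Integration proves the claim for $t<r$, and polygonal approximation extends it to all convex bodies. Letting $t \nearrow r$ and using $S_t \geq 0$ gives the claim for $t \geq r$.
\end{proof}

For $t<r$, let $g_t=h_t-\rho$ and define the cubic term
\begin{equation}\label{Cdef}
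C_t = \frac12 \int_{\partial K_t} g_t^2 \, ds + \frac12 \int g_t^2(g_t-\rho) \, d\theta .
\end{equation}
In the first integral, $g_t=x\cdot\nu-\rho$. For $t \geq r$ put $C_t=-2\pi\rho^3$.

\begin{lemma}[Moment identity]\label{identity}
For $0 \leq t \leq 1$,
\[
S_t-\rho\Theta_t = -3\rho^2D_t - 4\rho\int_0^t D_\tau \, d\tau + C_t .
\]
\end{lemma}
\begin{proof}
By \eqref{areas}, the integral on the right equals $\pi\rho^2-A_t$. If $t \geq r$ then both sides vanish. If $t<r$ then the claim is an identity for the single convex body $K_t$ and the number $\rho$. All its terms are continuous under Hausdorff convergence, and so we may assume $g=g_t$ is smooth.

We have $|x|^2=\rho^2+2\rho g+(g^2+g'^2)$ and $ds-\rho\,d\theta=(g+g'')\,d\theta$. The perimeter and area formulas give
\begin{equation}\label{quadratic}
\int (g+g'') \, d\theta = D_t , \qquad \int (g'^2-g^2) \, d\theta = 2\rho D_t + 2(\pi\rho^2-A_t) .
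\end{equation}
Integration by parts gives
\begin{equation}\label{cubic}
\int (g^2+g'^2)(g+g'') \, d\theta = \int \Big( g^3+\frac12 g^2g'' \Big) d\theta = C_t .
\end{equation}
Now substitute into $S_t-\rho\Theta_t=\int |x|^2(g+g'')\,d\theta$.
\end{proof}

Say that $K$ is \textbf{admissible} if it has area $\pi$ and a smooth support function $h$ with $h+h''>\eta$. Such a body is $\eta$-rounded, and $r>\eta$. Write $g=h-1$, and note that $g_t=g$ and $D_t=D$ for $0 \leq t \leq \eta$. Put
\[
X = \int g^2 \, d\theta , \qquad G = \int_{\partial K_\eta} g^2 \, ds = \int g^2 (h+h''-\eta) \, d\theta .
\]
The next proof uses Gage's device \cite{G83} of cutting a convex body into two halves of centrally symmetric ones.

\begin{lemma}[Choice of origin]\label{origin}
If $K$ is admissible then the origin can be placed at a point of $K$ so that
\[
X \leq \frac32 D , \qquad G+\eta X \leq \frac85 D , \qquad G + \int g^2(g-\sigma)_+ \, d\theta \leq \frac32 D .
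\]
\end{lemma}
\begin{proof}
Step 1. Let $x(\theta)$ be the boundary point with normal angle $\theta$. The chord from $x(\theta)$ to $x(\theta+\pi)$ splits $K$ into two pieces, which trade places when $\theta$ increases by $\pi$. Hence the pieces have equal area for some $\theta_0$. Place the origin at the midpoint of that chord. Then $h$ and $h'$ take the same values at $\theta_0$ as at $\theta_0+\pi$.

Restrict $h$ to either of the two half-circles with these endpoints, and extend it with period $\pi$. The result is a $C^1$, piecewise smooth support function. It describes an $\eta$-rounded body of area $\pi$, formed by one piece of $K$ and its reflection through the origin. Every quantity in the lemma, including $D$, is the average of its values for these two bodies. So it suffices to treat a body that is symmetric about the origin.

\smallskip
Step 2. For such a body write $D=2\pi\delta$. The perimeter of $K_\eta$ is $2\pi(\sigma+\delta)$. Steiner's formula gives $\pi \geq 2\pi\eta(\sigma+\delta)+\pi\eta^2$, which says $\delta \leq \delta_0$.

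The function $g$ has period $\pi$ and mean value $\delta$. Thus $\int g'^2\,d\theta \geq 4(X-2\pi\delta^2)$ by Wirtinger's inequality. Also $\int g'^2\,d\theta=X+2D$ by \eqref{quadratic} with $t=0$. Hence
\begin{equation}\label{Xbound}
X \leq \frac{2+4\delta}{3}\,D \leq \frac32 D .
\end{equation}

Bonnesen's inequality \cite{O79} states that a convex body of area $A$ and perimeter $L$ satisfies $\pi z^2-Lz+A \leq 0$ whenever $z$ lies between the inradius and circumradius. By symmetry $2h(\theta)$ is a width of $K$, and so we may take $z=h(\theta)$. This gives $g^2 \leq 2\delta h$. Therefore
\begin{equation}\label{Gbound}
G \leq 2\delta \int h(h+h''-\eta)\,d\theta = 2\delta(2\pi-\eta L_0) = 4\pi\delta(\sigma-\eta\delta) .
\end{equation}
From \eqref{Xbound} and \eqref{Gbound} we obtain $G+\eta X \leq (2\sigma+2\eta/3)D \leq 8D/5$.

\smallskip
Step 3. The support function of the symmetric body $K_\eta$ is half its width:
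\[
g(\theta)+\sigma = \frac14 \int |\sin(\theta-\varphi)| \, (h+h''-\eta)(\varphi) \, d\varphi .
\]
Thus $g+\sigma$ is an average, with respect to a probability measure in $\varphi$, of the functions $\ell|\sin(\theta-\varphi)|$ with $\ell=\pi(\sigma+\delta)/2$. Jensen's inequality yields
\[
\int g^2(g-\sigma)_+ \, d\theta = \int \Phi(g+\sigma) \, d\theta \leq J(\ell) .
\]
Add \eqref{Gbound} and apply Lemma~\ref{segment} to get the third inequality.
\end{proof}

The gradient of the second factor in \eqref{trial} leads to the integral
\[
T_t = \int_{\partial K_t} \frac{|Z|^2}{F} \, ds , \qquad \text{where} \quad Z = x-\rho\nu , \quad F = 1+\frac{|x|^2-\rho^2}{2} \geq \frac12 .
\]
For $t \geq r$ put $T_t=0$.

\begin{lemma}[Bounds on every parallel set]\label{layers}
If $K$ is admissible and the origin is chosen as in Lemma~\ref{origin}, then for $0 \leq t \leq 1$,
\[
C_t \leq \frac34 \big( 1+(\sigma-\rho)_+ \big) D , \qquad T_t \leq \Big( \frac34+5\max(\rho,\sigma)+\frac85\rho^2 \Big) D .
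\]
\end{lemma}
\begin{proof}
We may assume $t<r$. Note that $Z\cdot\nu=g_t$ and $|x|^2-\rho^2=2\rho g_t+|Z|^2$. At points where $F<1$, the positive number $\xi=\rho^2-|x|^2$ satisfies $\xi+|Z|^2=2\rho|g_t|$. Since $F \geq 1/2$, at those points
\[
\frac{|Z|^2}{F}-|Z|^2 = \frac{\xi|Z|^2}{2F} \leq \xi|Z|^2 \leq \rho^2g_t^2 .
\]
Where $F \geq 1$ the left side is nonpositive. Hence
\begin{equation}\label{Tsplit}
T_t \leq \int_{\partial K_t} |Z|^2 \, ds + \rho^2 \int_{\partial K_t} g_t^2 \, ds .
\end{equation}

(i) Suppose $t \leq \eta$, so that $\rho \geq \sigma$. Then $g_t=g$ and
\[
\int_{\partial K_t} g^2\,ds=G+(\rho-\sigma)X \leq \frac85 D.
\]
Substituting this formula into \eqref{Cdef} shows
\[
C_t = \frac12 G + \frac12 \int g^2(g-\sigma) \, d\theta \leq \frac34 D .
\]
Further, $|Z|^2=g^2+g'^2$ and $ds=(\rho+g+g'')\,d\theta$. By \eqref{cubic} and the relation $\int g'^2\,d\theta=X+2D$,
\[
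\int_{\partial K_t} |Z|^2 \, ds = C_t+\rho(2X+2D) \leq \Big(\frac34+5\rho\Big)D .
\]
The bound on $T_t$ follows from \eqref{Tsplit}.

(ii) Suppose $\eta<t<r$. Let $x \in \partial K_t$ be a point with a unique outward normal $\nu$; only countably many points are excluded. The nearest point to $x$ on $\partial K$ is $x+t\nu$. Hence $\tilde x=x+(t-\eta)\nu$ lies on $\partial K_\eta$, with normal $\nu$, and $\tilde x-\sigma\nu=x-\rho\nu$. That is, $Z$ and $Z\cdot\nu$ have the same values at $\tilde x$ as at $x$.

The map $\tilde x \mapsto x$ is the nearest point projection onto $K_t$, which does not increase length. Therefore
\[
\int_{\partial K_t} g_t^2 \, ds \leq G , \qquad \int_{\partial K_t} |Z|^2 \, ds \leq \int_{\partial K_\eta} |Z|^2 \, ds \leq \Big(\frac34+5\sigma\Big)D .
\]
The bound on $T_t$ follows again from \eqref{Tsplit}. Finally, $g_t \leq g$ because $K_t+t\D \subset K$, and $z^2(z-\rho)_+$ is nondecreasing in $z$. Thus
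\[
2C_t \leq G + \int g^2(g-\rho)_+ \, d\theta \leq G + \int g^2(g-\sigma)_+ \, d\theta + (\sigma-\rho)X ,
\]
and Lemma~\ref{origin} completes the proof.
\end{proof}

\section{\bf The first Robin eigenfunction of a convex body}\label{eigenfunction}

From now on fix $\beta=-\alpha>0$. In this section $K$ is a convex body of any area. Write
\[
Q_{K,k}[u] = \int_K (|\nabla u|^2+k^2u^2) \, dx - \beta\int_{\partial K} u^2 \, ds .
\]
The divergence theorem gives $Q_{K,\beta}[e^{\beta x_1}]=\beta\int_{\partial K} e^{2\beta x_1}(\nu_1-1)\,ds<0$. Hence
\[
\lambda_1(K;\alpha) = -k(K)^2 \qquad \text{for some number $k(K)>\beta$.}
\]
The first eigenvalue is simple, and it is the only one having a positive eigenfunction. The following estimate uses the classical maximum principle method for gradients; see for example \cite{Sp81}.

\begin{proposition}[Gradient bound and continuity]\label{gradient}\

(i) The positive first eigenfunction of a convex body $K$ satisfies $|\nabla u| \leq k(K)\,u$. In particular, $u$ is Lipschitz on $K$.

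(ii) If convex bodies $K^n$ converge in the Hausdorff metric to a convex body $K$, then $k(K^n) \to k(K)$.
\end{proposition}
\begin{proof}
Suppose first that $\partial K$ is smooth, and write $k=k(K)$. Then $u$ is smooth and, by Hopf's lemma, positive up to the boundary. Let $v=\log u$ and $P=|\nabla v|^2$. We have $\Delta v=k^2-P$, and so
\begin{equation}\label{bochner}
\Delta P+2\nabla v\cdot\nabla P = 2|\nabla^2v|^2 \geq 0 .
\end{equation}
Thus $P$ attains its maximum at a boundary point. There $P_s=0$ and $P_\nu \geq 0$, where $s$ denotes arclength.

On the boundary $v_\nu=\beta$ and $P=\beta^2+v_s^2$. If $v_s=0$ at the maximum point then $P \leq \beta^2<k^2$. Otherwise $v_{ss}=0$ at that point. Let $\kappa \geq 0$ be the curvature. Differentiating the boundary condition gives $\nabla^2v(\nu^\perp,\nu)=-\kappa v_s$, while the equation gives $\nabla^2v(\nu,\nu)=k^2-P-\kappa\beta-v_{ss}$. Hence
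\[
0 \leq \frac12 P_\nu = \beta(k^2-P-\kappa\beta)-\kappa v_s^2 = \beta(k^2-P)-\kappa P .
\]
Again $P \leq k^2$. This proves (i) for smooth bodies.

Next suppose $K^n \to K$, where each $K^n$ satisfies (i). Take the origin in the interior of $K$. For large $n$ we have $x\cdot\nu \geq c>0$ on $\partial K^n$, and so
\[
c\int_{\partial K^n} \phi^2 \, ds \leq \int_{K^n} (2\phi^2+2\phi\,x\cdot\nabla\phi) \, dx , \qquad \phi \in H^1 .
\]
This uniform trace inequality shows that the numbers $k_n=k(K^n)$ are bounded.

Normalize the eigenfunctions by $u_n(0)=1$, and extend $\log u_n$ to the plane with Lipschitz constant $k_n$. Along a subsequence, $k_n \to k$ and $u_n \to u>0$ locally uniformly, with the gradients converging weak-$*$ on bounded sets. The limit satisfies $|\nabla \log u| \leq k$. The indicator functions of $K^n$ converge in $L^1$, and the arclength measures on $\partial K^n$ converge weakly. For smooth $\phi$ we may therefore pass to the limit in
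\[
\int_{K^n} (\nabla u_n\cdot\nabla\phi+k_n^2u_n\phi) \, dx = \beta\int_{\partial K^n} u_n\phi \, ds .
\]
So $u$ is a positive eigenfunction on $K$. Thus $k=k(K)$, the whole sequence $k_n$ converges, and $K$ satisfies (i).

Applying this argument to smooth approximations of $K$ proves (i) in general. Applying it to an arbitrary sequence then proves (ii).
\end{proof}

\begin{corollary}[Dilation]\label{dilation}
For a convex body $K$, the eigenvalue $\lambda_1(\tau K;\alpha)$ is a strictly increasing function of $\tau>0$.
\end{corollary}
\begin{proof}
Let $u$ be the $L^2$-normalized first eigenfunction of $\tau K$, and let $k=k(\tau K)$. Differentiating the scaling relation $\lambda_1(\tau K;\alpha)=\tau^{-2}\lambda_1(K;\tau\alpha)$ gives
\[
\tau\frac{d}{d\tau}\lambda_1(\tau K;\alpha) = 2k^2-\beta\int_{\partial(\tau K)} u^2 \, ds = \int_{\tau K} (k^2u^2-|\nabla u|^2) \, dx \geq 0 .
\]
If equality held then $P$ would be constant, and so $v=\log u$ would be affine by \eqref{bochner}. That is impossible, since $\nabla v\cdot\nu=\beta$ on the boundary whereas $\int \nu\,ds=0$.
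\end{proof}

\begin{lemma}[Extending across circular arcs]\label{extension}
Let $a,\e>0$, and let $N \subset M$ be convex bodies such that $N$ is $a$-rounded and $M \subset N+\e\D$. Suppose $\Sigma=\partial N \cap \inte M$ is a union of open circular arcs of radius $a$. If
\[
2\big(k(N)^2-\beta^2\big)(a+\e) \leq \beta ,
\]
then $k(M) \geq k(N)$.
\end{lemma}
\begin{proof}
Let $u$ be the positive first eigenfunction of $N$, and $k=k(N)$. The body $N$ has a unique supporting line at each boundary point. At points of $\partial N \cap \partial M$ this line also supports $M$. Hence the points of $\inte M \setminus N$ have the unique representation
\[
y+t\nu(y), \qquad y \in \Sigma, \quad 0<t<H(y) ,
\]
where $H(y) \leq \e$ and $y+H(y)\nu(y) \in \partial M$. The area element is $(1+t/a)\,dt\,ds(y)$.

Extend $u$ to a Lipschitz function on $M$ by $u(y+t\nu)=u(y)e^{\beta t}$. The eigenfunction is smooth up to $\Sigma$, and there $u_s^2 \leq (k^2-\beta^2)u^2$ by Proposition~\ref{gradient} and the boundary condition. Hence the extension also satisfies $|\nabla u| \leq ku$.

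The hypothesis implies $2k^2 \leq 2\beta^2+\beta/(a+t)$ for $0 \leq t \leq \e$, which means
\[
2k^2e^{2\beta t}\Big(1+\frac ta\Big) \leq \beta\,\frac{d}{dt}\Big[ e^{2\beta t}\Big(1+\frac ta\Big) \Big] .
\]
Integrating along the normals gives
\begin{align*}
\int_{M\setminus N} (|\nabla u|^2+k^2u^2) \, dx
& \leq \beta\int_\Sigma u^2 \Big[ e^{2\beta H}\Big(1+\frac Ha\Big)-1 \Big] ds \\
& \leq \beta\int_{\partial M\setminus N} u^2 \, ds - \beta\int_\Sigma u^2 \, ds .
\end{align*}
For the last step, use polar coordinates about the center of each arc: arclength on $\partial M$ is at least $(a+H)\,d\theta$. Since $\partial N \setminus \Sigma=\partial M \cap N$, we conclude $Q_{M,k}[u] \leq Q_{N,k}[u]=0$.
\end{proof}

\section{\bf Proofs of main theorems}\label{proofs}

\begin{proof}[\bf Proof of Theorem~\ref{rounding}]
Write $k=k(K)>\beta$, so that $2(k^2-\beta^2)a=\beta$. Consider all convex bodies $M \subset K$ with $k(M) \leq k$. The constant trial function shows that the area and perimeter of such a body satisfy $A/L \geq \beta/k^2$. Its inradius is at least $A/L$, and so these bodies cannot degenerate. By Blaschke's selection theorem and Proposition~\ref{gradient}(ii), one of them has least area. Call it $M$.

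The set of $c \geq 0$ for which $M$ is $c$-rounded is a closed interval $[0,a_0]$. We must show $a_0 \geq a$. Suppose $a_0<a$, and let $r \geq a_0$ be the inradius of $M$.

The body $M$ is not a disk. If it were, its radius would be $a_0$, and the first part of Lemma~\ref{diskbounds} would give after rescaling that
\[
k(M)^2-\beta^2>\beta/a_0>2(k^2-\beta^2),
\]
contrary to $k(M) \leq k$.

We construct $a_n$-rounded bodies $N^n \subsetneq M$ with $N^n \to M$ and $a_n \to a_0$, such that $\partial N^n \cap \inte M$ consists of open circular arcs of radius $a_n>0$.

(i) If $a_0=r$ then $M$ is the sum of a line segment and $a_0\D$. Shorten the segment slightly at one end, and take $a_n=a_0$.

(ii) If $a_0<r$, choose $a_n \in (a_0,r)$ decreasing to $a_0$, and let $N^n=M_{a_n}+a_n\D$. These bodies are proper subsets of $M$ and converge to $M_{a_0}+a_0\D=M$.

To check the arc condition, write a point $y \in \partial N^n \cap \inte M$ as $x+a_n\nu$, where $\nu$ is an outward unit normal of $M_{a_n}$ at $x$. The body $M_{a_n}$ has interior points and is defined by the constraints $z\cdot\omega \leq h_M(\omega)-a_n$, $|\omega|=1$, where $h_M$ is the support function of $M$. Hence its normal cone at $x$ has opening less than $\pi$ and is generated by the directions $\omega$ whose constraint is active at $x$. In particular the edges of the cone are active directions. The direction $\nu$ is not active, because $y \in \inte M$. So $\nu$ is interior to the cone, and $\partial N^n$ is an arc centered at $x$ near the point $y$.

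In both cases $k(N^n) \to k(M) \leq k$. Since $a_0<a$, the hypothesis of Lemma~\ref{extension} holds for large $n$. That lemma gives $k(N^n) \leq k(M) \leq k$, which contradicts the minimality of the area of $M$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{main}]
By scaling we may assume $K$ has area $\pi$. Put $k=k(\D)$, and use the notation of Sections~\ref{lemmas} and~\ref{parallel}. The first eigenfunction of the disk is $U(|x|)$, and so $\beta U(1)^2=m(1)$. Regard $t=\dist(x,\partial K)$ and $\rho=1-t$ as Lipschitz functions on $K$. Almost everywhere, $\nabla\rho=\nu$ is the outward normal of $K_t$.

\smallskip
Step 1 (Weak coupling). Suppose $k^2 \leq 5$. Here parallel coordinates suffice, as in \cite{FK15}. By the coarea formula,
\[
Q_{K,k}[U(\rho)] = \int_0^1 f(\rho)L_t \, dt - m(1)L_0 = \int_0^1 f(\rho)D_t \, dt - m(1)D .
\]
The second equality holds because $\rho f=(\rho m)'$. The function $D-D_t$ is nonnegative with integral $D$, by Lemma~\ref{decay} and \eqref{areas}. Since $f \geq k^2$, we get
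\[
Q_{K,k}[U(\rho)] \leq D \Big( \int_0^1 f \, d\rho - k^2 - m(1) \Big) .
\]
If $K$ is not a disk then the right side is negative by Lemma~\ref{smallk}, and so $\lambda_1(K;\alpha)<-k^2$.

For the rest of the proof, suppose $k^2 \geq 5$.

\smallskip
Step 2 (The product trial function). Suppose $K$ is admissible, and choose the origin by Lemma~\ref{origin}. Let $u=U(\rho)\sqrt F$, as in \eqref{trial}. We will prove
\begin{equation}\label{key}
Q_{K,k}[u] \leq \gamma(k) D .
\end{equation}

Since $\nabla F=x-\rho\nu=Z$,
\[
|\nabla u|^2+k^2u^2 = fF + m\,(x\cdot\nu-\rho) + \frac{U^2|Z|^2}{4F} .
\]
Integrating over the parallel curves, we find
\begin{align*}
Q_{K,k}[u] = \int_0^1 \Big[ \Big(1-\frac{\rho^2}{2}\Big)fL_t + \frac12 fS_t + m(2A_t-\rho L_t) + \frac14U^2T_t \Big] dt & \\
{} - \frac{m(1)}{2}(L_0+S_0) & .
\end{align*}
Recall $f=m'+m/\rho$. Because $m' \geq 0$ and $m(0)=0$, Lemma~\ref{decay} implies
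\[
\int_0^1 m'(\rho)S_t \, dt \leq m(1)S_0 - \int_0^1 m(\rho)(4A_t+\Theta_t) \, dt .
\]
After inserting this estimate, the terms with $A_t$ and $S_0$ cancel, leaving
\begin{align*}
Q_{K,k}[u] \leq {} & \int_0^1 \Big[ \Big(1-\frac{\rho^2}{2}\Big)f-\rho m \Big] L_t \, dt - \frac{m(1)}{2}L_0 \\
& + \int_0^1 \Big[ \frac{m}{2\rho}(S_t-\rho\Theta_t) + \frac14U^2T_t \Big] dt .
\end{align*}
In the first line we may replace $L_t$ by $D_t$ and $L_0$ by $D$, since $\rho$ times the bracket is the derivative of $\rho m(1-\rho^2/2)$. In the second line we apply Lemma~\ref{identity}, together with
\[
\int_0^1 2m(\rho)\int_0^t D_\tau \, d\tau \, dt = \int_0^1 \big(U(\rho)^2-1\big)D_t \, dt .
\]
The coefficients of $D_t$ add up to $w(\rho)$. Thus
\begin{equation}\label{reduced}
Q_{K,k}[u] \leq \int_0^1 wD_t \, dt - \frac{m(1)}{2}D + \int_0^1 \Big[ \frac{m}{2\rho}C_t+\frac14U^2T_t \Big] dt .
\end{equation}

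The nonnegative function $D-D_t$ has integral $D$, and vanishes for $\rho \geq \sigma$ because $K$ is admissible. Hence Lemma~\ref{wmin} gives
\[
\int_0^1 wD_t \, dt \leq D \Big( \int_0^1 w \, d\rho - k^2 \Big) .
\]
Substituting this bound and those of Lemma~\ref{layers} into \eqref{reduced} yields \eqref{key}.

\smallskip
Step 3 (Rounded bodies). For admissible $K$ the origin lies in $K$, and so $F \leq 1+\operatorname{diam}(K)^2$. Since $\gamma(k)<0$ by Lemma~\ref{largek}, inequality \eqref{key} gives
\begin{equation}\label{quantitative}
\lambda_1(K;\alpha) \leq -k^2 - \frac{|\gamma(k)|\,D}{\pi U(1)^2\big(1+\operatorname{diam}(K)^2\big)} .
\end{equation}
Every $\eta$-rounded body $K'+\eta\D$ of area $\pi$ is a Hausdorff limit of admissible ones. Indeed, mollify the support function of $K'$, add a small positive constant, and multiply by a factor close to $1$ to make the area of the sum with $\eta\D$ equal to $\pi$. By Proposition~\ref{gradient}(ii), inequality \eqref{quantitative} extends to all $\eta$-rounded bodies of area $\pi$. The only such body with $\lambda_1 \geq -k^2$ is therefore the unit disk.

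\smallskip
Step 4 (General convex bodies). Suppose $K$ has area $\pi$ and $\lambda_1(K;\alpha) \geq -k^2$. We show $K$ is a disk. By Lemma~\ref{diskbounds},
\[
\frac{\beta}{2(k(K)^2-\beta^2)} \geq \frac{\beta}{2(k^2-\beta^2)} \geq \eta .
\]
So Theorem~\ref{rounding} provides an $\eta$-rounded body $M \subset K$ with $\lambda_1(M;\alpha) \geq -k^2$. Choose $\tau \geq 1$ such that $\tau M$ has area $\pi$. This body is also $\eta$-rounded, and by Corollary~\ref{dilation},
\[
\lambda_1(\tau M;\alpha) \geq \lambda_1(M;\alpha) \geq -k^2 .
\]
Step 3 shows that $\tau M$ is a unit disk, so that both inequalities are equalities. Strict monotonicity in Corollary~\ref{dilation} forces $\tau=1$. Then $M \subset K$ and the two bodies have the same area, and so $K=M$ is a disk.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{trace}]
Let $K^*$ be a disk with the same area as $K$, and put $\beta=\Lambda(K^*;k)$. Then $\lambda_1(K^*;-\beta)=-k^2$. If $K$ is not a disk then $\lambda_1(K;-\beta)<-k^2$ by Theorem~\ref{main}. Hence $Q_{K,k}[u]<0$ for some $u$, which means $\Lambda(K;k)<\beta$.
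\end{proof}

\end{document}
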